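# Cut points do not determine the resistance exponent of random walk in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a simple random walk in $\mathbb Z^d$, $d=2,3$, and let $R_n$ be the effective resistance between $S_0$ and $S_n$ in the network formed by the first $n$ steps. The cut edges of the walk are resistors in series, and their expected number is of order $n^{1-\xi/2}$, where $\xi=\xi_d(1,1)$ is the Brownian intersection exponent. We prove that the resistance grows with a strictly larger exponent: for some $\theta>1-\xi/2$,
$$\mathbf P[R_n\ge n^\theta]\to1,\qquad n\to\infty .$$
In the plane this gives $\theta>3/8$, which answers a question of Bäumler and Hutchcroft.

## 1 Introduction

This paper compares the electrical resistance of a random walk path with its number of cut points. Let $d\in\{2,3\}$, and let $B,B'$ be independent Brownian motions in $\mathbb R^d$ with distinct starting points. The intersection exponent $\xi=\xi_d(1,1)$ is defined by
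$$\mathbf P\bigl[B[0,t]\cap B'[0,t]=\emptyset\bigr]=t^{-\xi/2+o(1)},\qquad t\to\infty .$$
Lawler, Schramm and Werner [LSW1, LSW2] computed the planar intersection exponents, and with them the dimensions of the cut points, the frontier and the pioneer points of a Brownian path. In particular $\xi=5/4$ for $d=2$. For $d=3$ one has $1/2<\xi<1$ [L3]. We write
$$\zeta=\xi/2,\qquad \delta=1-\zeta .$$

Let $S$ be a simple random walk in $\mathbb Z^d$. Regard each of its first $n$ steps as a unit resistor, and let $R_n$ be the effective resistance between $S_0$ and $S_n$. Let $C_n$ be the number of times $t<n$ with $S[0,t]\cap S[t+1,n]=\emptyset$. Then $R_n\ge C_n$, and Lawler [L2] showed that $\mathbf E[C_n]\asymp n^\delta$.

The study of the resistance of a random walk goes back to Banavar, Harris and Koplik [BHK]. In high dimensions the cut points account for its growth: see Croydon [Cr] for $d\ge5$, and Shiraishi [Sh1] for the power of the logarithm in $d=4$. For $d=2,3$, Shiraishi [Sh2] studied growth exponents and subdiffusivity on a conditioned two-sided trace, and [Sh3] treats the graph distance in three dimensions.

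Bäumler and Hutchcroft [BH] prove the existence of resistance exponents in a general self-similar setting. In the Brownian case, their lower bound is the cut point exponent $\delta$. Their planar simulations give a value close to $\delta=3/8$, and they ask whether the two exponents are equal [BH, Section 1.4]. We show that they are not.

**Theorem 1.1.** *For $d=2,3$, there exists $\theta>1-\xi/2$ such that*
$$\lim_{n\to\infty}\mathbf P[R_n\ge n^\theta]=1 .$$

Let $\mathcal G_n$ be the graph formed by the edges that the walk has crossed by time $n$, each counted once.

**Corollary 1.2.** *There exists $\varepsilon>0$ such that, with probability tending to one, both the resistance and the distance between $S_0$ and $S_n$ in $\mathcal G_n$ are at least $n^\varepsilon(1+C_n)$.*

**Proof.** The distance is at least the resistance in $\mathcal G_n$, which is at least $R_n$ by Rayleigh monotonicity. Apply Theorem 1.1, and Markov's inequality to $C_n$. ∎

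**Corollary 1.3.** *There exists $\varepsilon>0$ such that, with probability tending to one, the commute time between $S_0$ and $S_n$ for simple random walk on $\mathcal G_n$ is at least $n^{2-\xi/2+\varepsilon}$. In the plane this is $n^{11/8+\varepsilon}$.*

**Proof.** The commute time is twice the number of edges times the resistance, and $\mathcal G_n$ has $n^{1-o(1)}$ edges in probability [DE]. ∎

The theorem falls short of identifying the resistance exponent, and the proof gives no useful numerical value of $\theta$. It also leaves open the conjecture that the planar graph distance grows like $n^{1/2+o(1)}$, which is the discrete form of Burdzy's percolation dimension problem [Bu].

Here is an outline of the argument. Divide $[0,n]$ into $M$ equal blocks. With positive probability, about $M^\delta$ of them separate the past from the future. In a positive fraction of these, the walk draws a figure shaped like the letter $\Theta$, with three strands in parallel. The strands contain no cut point of the whole walk. Yet the block has resistance comparable to that of a shorter walk, since each strand is such a walk. We show that the blocks obtained from different values of $M$ are in series. Every scale therefore makes a separate contribution, and summing over many scales raises the exponent.

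Section 2 states the resulting recursion. Section 3 collects the estimates on $\xi$ that we need, and Section 4 proves the recursion. Section 5 passes from positive probability to high probability.

The counting of blocks follows Lawler's second moment argument for cut points [L1], and the addition of resistances is a form of the Nash-Williams inequality. The general strategy of gaining a factor at each scale to separate two exponents is familiar from percolation; see for instance [BN, DHS].

Throughout, $c,C$ are positive constants that may change from line to line, and numbered constants stay fixed. We write $e,e'$ for the first two coordinate vectors, $x_1$ for the first coordinate of $x$, and $\mathbb B(r)$ for the closed ball of radius $r$ about $0$. Brownian motion is normalized to be the scaling limit of $S$. Walks are interpolated linearly when compared with it.

## 2 The recursion

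For a nearest-neighbour path $\omega=(\omega_0,\dots,\omega_n)$ and a function $f$ on its vertices, set
$$\mathcal E_\omega(f)=\sum_{i=1}^n\bigl(f(\omega_i)-f(\omega_{i-1})\bigr)^2 .$$
The resistance between two disjoint nonempty sets of vertices is the reciprocal of the least value of $\mathcal E_\omega(f)$ over functions equal to $0$ on the first set and $1$ on the second.

Write $\hat x=(x-\omega_0)/\sqrt n$. We call $\omega$ a *crossing* if
$$\hat\omega_i\in[-1,7]\times[-2,2]^{d-1}\ \text{ for all } i,\qquad |\hat\omega_n-6e|\le 1/10 .$$
For a crossing, let $W(\omega)>0$ be the resistance in $\omega$ between $\{\hat x_1\le1\}$ and $\{\hat x_1\ge5\}$. The minimizing function is called the *potential* of $\omega$. If $\omega$ is not a crossing, put $W(\omega)=0$.

By the invariance principle, there is $p_*>0$ such that $S[0,n]$ is a crossing with probability at least $p_*$ for all large $n$. Given $p\in(0,p_*]$, define
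$$w_k=\max\bigl\{a\ge0:\ \mathbf P[\,W(S[0,16^k])\ge a\,]\ge p\bigr\}.$$
Then $w_k>0$ for all large $k$.

**Proposition 2.1.** *There is a choice of $p\in(0,p_*]$ for which the following statements hold.*

*(i) There exist $c_0>0$ and $j_0\ge1$ such that, for every $J\ge j_0$ and all sufficiently large $k$,*
$$w_k\ge c_0\sum_{j=j_0}^{J}16^{j\delta}\,w_{k-j-1}.$$

*(ii) For every $\varepsilon>0$ there exists $L$ such that, for all sufficiently large $k$ and all $n\in[16^k,16^{k+1})$,*
$$\mathbf P\Bigl[R_n\ge\min_{k-L\le l\le k}w_l\Bigr]\ge1-\varepsilon .$$

The essential point in (i) is that $c_0$ does not depend on $J$.

**Proof of Theorem 1.1** (assuming Proposition 2.1). Put $u_k=16^{-k\delta}w_k$, and fix $J$ with $c_016^{-\delta}(J-j_0+1)\ge2$. By (i), for large $k$,
$$u_k\ge2m_k,\qquad\text{where } m_k=\min_{k-J-1\le i<k}u_i>0 .$$
Hence $m_k$ is eventually nondecreasing and satisfies $m_{k+J+1}\ge2m_k$. It follows that $w_k\ge c\,16^{k\delta}2^{k/(J+1)}$ for large $k$. By (ii), the theorem holds for any $\theta$ with
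$$\delta<\theta<\delta+\frac1{4(J+1)} .\qquad ∎$$

## 3 Previous results on $\xi(1,1)$

### 3.1 Estimates up to constants

We use three standard Brownian estimates, due to Lawler [L1]. See also [L3], and the later accounts [LSW3] for the plane and [LV] for three dimensions.

First, if $B,B'$ start at $x,y$, then for all $t>0$,
$$\mathbf P\bigl[B[0,t]\cap B'[0,t]=\emptyset\bigr]\le C\bigl(|x-y|^2/t\bigr)^{\zeta}. \tag{3.1}$$

Next, start $B$ at $-e$ and $B'$ at a point $y$ with $|y-e|\le1/10$. Let $\gamma,\gamma'$ be the paths stopped on reaching $\partial\mathbb B(R)$, and let $\mathcal A_R$ be the event that they are disjoint. For $R\ge2$,
$$\mathbf P[\mathcal A_R]\le CR^{-\xi}. \tag{3.2}$$

Finally, let $\mathcal A_R^+\subset\mathcal A_R$ be the event that the paths are also separated at both ends:

- $\gamma\cap\mathbb B(3)\subset\{x_1<-1/2\}$ and $\gamma'\cap\mathbb B(3)\subset\{x_1>1/2\}$;
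- $\gamma$ lies in $\{x_1<R/2\}$ and ends in $\{x_1<-3R/4\}$;
- $\gamma'$ lies in $\{x_1>-R/2\}$ and ends in $\{x_1>3R/4\}$.

The separation lemma, in the two-sided form used to prove supermultiplicativity, gives
$$\mathbf P[\mathcal A_R^+]\ge cR^{-\xi},\qquad R\ge10, \tag{3.3}$$
uniformly in $y$. About the value of the exponent, we use only that $0<\zeta<1$.

### 3.2 Estimates at fixed times

In this subsection $\lambda\ge1$ is fixed, and constants may depend on it.

**Lemma 3.1.** *Let $M$ be sufficiently large and let $s,t\in[M/4,M]$. Start $B$ at $-\lambda e$ and $B'$ at a point $y$ with $|y-\lambda e|\le\lambda/10$. With probability at least $cM^{-\zeta}$, the paths $\beta=B[0,s]$ and $\beta'=B'[0,t]$ satisfy:*

*(a) $\beta\cap\beta'=\emptyset$;*

*(b) $\beta\cap\mathbb B(3\lambda)\subset\{x_1<-\lambda/2\}$ and $\beta'\cap\mathbb B(3\lambda)\subset\{x_1>\lambda/2\}$;*

*(c) $\beta/\sqrt M\subset(-\frac72,1)\times(-1,1)^{d-1}$ and $\beta'/\sqrt M\subset(-1,\frac72)\times(-1,1)^{d-1}$;*

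*(d) $|B_s/\sqrt M+3e|<1/40$ and $|B'_t/\sqrt M-3e|<1/40$.*

**Proof.** In the setting of (3.2), let $T,T'$ be the durations of $\gamma,\gamma'$. Split each duration at the hitting times of the spheres of radius $2^i$. The strong Markov property and (3.2) give
$$\mathbf E[T+T';\mathcal A_R]\le C\sum_{1\le 2^i\le R}4^i\,2^{-i\xi}\le CR^{2-\xi}.$$
By (3.3) and Markov's inequality, there is a constant $K$ such that
$$\mathbf P[\mathcal A^+_R,\ T+T'\le KR^2]\ge cR^{-\xi}.$$

Choose $\varepsilon\le1/2$ with $K\varepsilon^2\le1/8$. Apply the last estimate with $R=\varepsilon\sqrt M/\lambda$, and dilate space by $\lambda$. On an event of probability at least $cM^{-\zeta}$, both paths reach radius $\varepsilon\sqrt M$ by time $M/8$ and are separated as in $\mathcal A_R^+$.

Given this, with probability at least $c$ the rest of $B[0,s]$ stays in
$$\sqrt M\,\bigl((-\tfrac72,-\tfrac\varepsilon2)\times(-1,1)^{d-1}\bigr)$$
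and ends as required in (d). Independently, $B'$ does the mirror image of this with probability at least $c$. Then (a)–(d) hold. ∎

**Lemma 3.2.** *Let $B,Y,B'$ be independent Brownian motions from $0$. Let $M\ge1$, $0\le g\le M/2$ and $|v|,|v'|\le3\lambda$. The probability that the three sets*
$$B[0,M/4],\qquad v+Y[0,g],\qquad v+Y_g+v'+B'[0,M/4]$$
*are pairwise disjoint is at most $CM^{-\zeta}(1+g)^{-\zeta}$.*

**Proof.** Put $h=g/4$. Let $E_1$ be the event that $B[0,h]$ misses $v+Y[0,h]$. Let $E_2$ be the event that $Y[g-h,g]-Y_g$ misses $v'+B'[0,h]$. These events depend on disjoint families of increments. By (3.1) and time reversal, each has probability at most $C(1+h)^{-\zeta}$.

Write $B_h$ as the sum of $B_{2s}-B_s$ over $s=h/2,h/4,\dots$. Each such increment is independent of the event that $B[0,s]$ misses $v+Y[0,s]$, and this event contains $E_1$. By Minkowski's inequality and (3.1),
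$$\mathbf E\bigl[|B_h|^2;E_1\bigr]^{1/2}\le C\sum_s s^{(1-\zeta)/2}\le Ch^{(1-\zeta)/2}.$$
The same bound holds for $Y_h$ on $E_1$, and for $B'_h$ and $Y_g-Y_{g-h}$ on $E_2$. The increment $Y_{g-h}-Y_h$ is independent of $E=E_1\cap E_2$. Therefore $\Delta=v+Y_g+v'+B'_h-B_h$ satisfies
$$\mathbf E\bigl[|\Delta|^2;E\bigr]\le C(1+h)^{1-2\zeta}.$$

After time $h$, the first and third paths start at distance $|\Delta|$ and must avoid each other for a time at least $M/8$. By (3.1) and Hölder's inequality, the probability in the lemma is at most
$$CM^{-\zeta}\,\mathbf E\bigl[|\Delta|^{2\zeta};E\bigr]\le CM^{-\zeta}\,\mathbf E\bigl[|\Delta|^{2};E\bigr]^{\zeta}\,\mathbf P[E]^{1-\zeta}\le CM^{-\zeta}(1+h)^{-\zeta}.\qquad ∎$$

## 4 Theta blocks

In this section we prove Proposition 2.1(i).

### 4.1 Construction

We begin with a classical consequence of the second moment method. It is false for $d\ge4$.

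**Lemma 4.1.** *There exist $\lambda\ge10$ and $c>0$ such that, for every large integer $r$, the following holds with probability at least $c$. The path $S[0,r^2]$ lies in $\mathbb B(r)$, and for every lattice point $x\in\mathbb B(r)$, an independent walk $S'[0,r^2]$ from $x$ has conditional probability at least $c$ of meeting it while staying within distance $\lambda r$ of $x$.*

**Proof.** Let $Z$ count the pairs $(i,j)$ with $i\le r^2$, $r^2/2\le j\le r^2$ and $S_i=S'_j$. Put $G(y)=\sum_{j\le r^2}\mathbf P[S_j=y]$. The event $S[0,r^2]\subset\mathbb B(r)$ has probability bounded below. On it, the local central limit theorem gives, uniformly in $x$,
$$\mathbf E[Z\mid S]\ge cr^{4-d},\qquad \mathbf E[Z^2\mid S]\le Cr^{2-d}\sum_{i,i'\le r^2}G(S_i-S_{i'}).$$
The last sum does not depend on $x$, and its mean is at most
$$Cr^2\sum_{i,j\le r^2}(1+i+j)^{-d/2}\le Cr^{6-d}.$$
By Markov's inequality, with probability bounded below the path stays in $\mathbb B(r)$ and the sum is at most $Cr^{6-d}$. Then $\mathbf P[Z>0\mid S]\ge c$ for every $x$. Choose $\lambda$ so that $S'$ moves a distance $\lambda r$ within $r^2$ steps with probability at most $c/2$. ∎

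This value of $\lambda$ is fixed from now on.

Consider a path of $m=16^{l+1}$ steps, divided into 16 consecutive *pieces* of $16^l$ steps each. Put
$$r=4^l,\qquad \rho=\lambda\sqrt m=4\lambda r,\qquad D^\pm=\mathbb B(2\rho)\cap\{\pm x_1\ge5r/2\}.$$
Use coordinates in which the path starts at $-\rho e$. For $a>0$, we call the path a *theta block of strength $a$* if it satisfies the following conditions.

**(T1)** Pieces 1–3 and 9–11 lie in $D^-$. Pieces 5–7 and 13–16 lie in $D^+$. The path ends within distance $\rho/10$ of $\rho e$.

**(T2)** Piece 4, the reflection of piece 8 in $\{x_1=0\}$, and piece 12 are crossings with $W\ge a$. They start within distance $r/10$ of $-3re-5re'$, $-3re$ and $-3re+5re'$, respectively.

**(T3)** Piece 2 meets piece 10, and piece 6 meets piece 14.

Pieces 4, 8 and 12 are the *strands*. They are pairwise disjoint, because their second coordinates lie in disjoint intervals. The whole block lies in $\mathbb B(2\rho)$.

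**Lemma 4.2.** *There is $c_1>0$ such that, for all large $l$ and all $a>0$, the walk $S[0,16^{l+1}]$ is a theta block of strength $a$ with probability at least*
$$c_1\,\mathbf P\bigl[W(S[0,16^l])\ge a\bigr]^3 .$$

**Proof.** Reveal the pieces in order.

Use the odd pieces and piece 16 to steer. Each must stay in its assigned set $D^\pm$ and end within $r/10$ of a target. The target is $-\rho e/2$ before pieces 2 and 10, and $\rho e/2$ before pieces 6 and 14. Before a strand, it is the starting point prescribed by (T2). For pieces 15 and 16 it is $\rho e$.

Require pieces 2 and 6 to have the property of Lemma 4.1, relative to their starting points. Require pieces 10 and 14 to meet them while moving a distance at most $\lambda r=\rho/4$. Each of these four requirements has conditional probability at least $c$, and each keeps its piece inside the assigned set.

The sets $D^\pm$ are convex, and the start and target of every steering piece are at distance at least $r/4$ from the boundary. By the invariance principle, each steering piece also succeeds with conditional probability at least $c$.

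Finally, each strand contributes a factor $\mathbf P[W(S[0,16^l])\ge a]$. ∎

### 4.2 Good blocks are in series

Let $n=16^k$, $M=16^j$ and $m=n/M$. We only consider $j$ so large that $M\ge4\lambda^2$ and Lemma 3.1 applies, and $k$ so large that $w_{k-j-1}>0$. The *blocks of level $j$* are the paths
$$S[im,(i+1)m],\qquad M/4\le i<3M/4 .$$
The *past* of such a block is $S[0,im]$, and its *future* is $S[(i+1)m,n]$.

Use the coordinates in which the block starts at $-\rho e$. Divide space by $\sqrt m$ and time by $m$. We say that the block is *isolated* if its reversed past $\beta$ and its future $\beta'$ satisfy (a)–(d) of Lemma 3.1, and
$$\operatorname{dist}(\beta,\beta')>\eta_j .$$
The number $\eta_j>0$ will be chosen in Lemma 4.4. A block is *good* if it is isolated and is a theta block of strength $w_{k-j-1}$. Let $N_j$ be the number of good blocks of level $j$.

**Lemma 4.3.** *For any finite set of levels,*
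$$W(S[0,n])\ge\frac13\sum_jN_j\,w_{k-j-1}.$$

**Proof.** We may assume that there is a good block. Conditions (c) and (d), together with $2\rho\le\sqrt n$, then show that $S[0,n]$ is a crossing. They also show that, for every good block, the vertices of $S[0,n]$ with $\hat x_1\le1$ belong to its past, and those with $\hat x_1\ge5$ belong to its future.

*Step 1.* Let $b$ be a good block, of strength $a_b=w_{k-j-1}$. We define a function $f_b$ on the vertices of $S[0,n]$, using the coordinates of $b$.

- Set $f_b=0$ on the past and on the pieces assigned to $D^-$.
- Set $f_b=1$ on the future and on the pieces assigned to $D^+$.
- On pieces 4 and 12, use their potentials.
- On piece 8, use $1-g(\bar x)$, where $\bar x$ is the reflection of $x$ and $g$ is the potential of the reflected piece.

These prescriptions agree at shared vertices. The strands are disjoint, and on each of them the function equals $0$ for $x_1\le-2.1r$ and $1$ for $x_1\ge2.1r$. By (b), the past meets the block only where $x_1<-\rho/2$, and the future only where $x_1>\rho/2$. By (a), the past does not meet the future.

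Thus $f_b$ changes only along steps of the three strands, and
$$\mathcal E_{S[0,n]}(f_b)\le3/a_b .$$

*Step 2.* We claim that no step of the walk belongs to strands of two different good blocks. Suppose that one does. Blocks and pieces occupy 16-adic time intervals, so the shorter block is contained, in time, in a strand of the longer block.

Pieces 4 and 8 lie between pieces 2 and 10, and piece 12 lies between pieces 6 and 14. By (T3), the past of the shorter block therefore meets its future. This contradicts (a).

*Step 3.* Put $A=\sum_ba_b$ and $f=A^{-1}\sum_ba_bf_b$, where the sums run over good blocks. Then $f$ is admissible in the definition of $W(S[0,n])$. By Step 2 there are no cross terms in its energy, so
$$\mathcal E_{S[0,n]}(f)=A^{-2}\sum_ba_b^2\,\mathcal E_{S[0,n]}(f_b)\le3/A .\qquad ∎$$

### 4.3 Counting good blocks

To close the recursion, we need a lower bound on a probability that does not depend on the quantile level $p$.

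**Lemma 4.4.** *There is $p_1>0$, depending only on $d$, and a choice of the numbers $\eta_j$, with the following property. For every $p\in(0,p_*]$ there exist $c_2>0$ and $j_0$ such that, for each $j\ge j_0$ and all sufficiently large $k$,*
$$\mathbf P\bigl[N_j\ge c_216^{j\delta}\bigr]\ge p_1 .$$

**Proof.** In this proof $c,C$ depend only on $d$. Fix $j$, and let $\pi$ be the probability that a given block of level $j$ is a theta block of strength $w_{k-j-1}$. By Lemma 4.2, $\pi\ge c_1p^3$ for large $k$.

*First moment.* Condition on the increments of one block, and suppose that they form a theta block. After rescaling, its reversed past and its future are independent walks. They start at $-\lambda e$ and at a point $y$ with $|y-\lambda e|\le\lambda/10$, and their durations lie in $[M/4,M]$.

We claim that, for a suitable $\eta_j$ and all large $k$, the conditional probability of isolation is at least half of the bound in Lemma 3.1, uniformly in $y$ and in the block. If not, the bound fails for one fixed block index along a sequence with $k\to\infty$, $\eta_j\to0$ and $y$ convergent. For fixed $\eta>0$, conditions (a)–(d) together with $\operatorname{dist}(\beta,\beta')>\eta$ define an open set of pairs of paths. Applying the invariance principle to this set and letting $\eta\to0$ contradicts Lemma 3.1.

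There are $M/2$ blocks, so
$$\mathbf E[N_j]\ge c\,\pi M^{\delta}. \tag{4.1}$$

*Second moment.* Condition on the increments of two blocks $i<i'$, and suppose that both are theta blocks. Their rescaled displacements $v,v'$ have norm at most $3\lambda$. If both blocks are isolated, the three remaining portions of the rescaled walk are at mutual distance at least $\eta_j$.

This is a closed condition, and it implies disjointness. The invariance principle, compactness in $(v,v')$, and Lemma 3.2 with $g=i'-i-1$ therefore give, for large $k$,
$$\mathbf P[\text{blocks } i \text{ and } i' \text{ are good}]\le C\pi^2M^{-\zeta}(i'-i)^{-\zeta}.$$
Summing over pairs and using (4.1),
$$\mathbf E[N_j^2]\le\mathbf E[N_j]+C\pi^2M^{2\delta}\le\mathbf E[N_j]+C\,\mathbf E[N_j]^2 .$$

Choose $j_0$, depending on $p$, so that (4.1) forces $\mathbf E[N_j]\ge1$ for $j\ge j_0$. The Paley–Zygmund inequality then gives
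$$\mathbf P\bigl[N_j\ge\tfrac12\mathbf E[N_j]\bigr]\ge\frac1{4(C+1)}=:p_1 .$$
By (4.1), we may take $c_2=c\,c_1p^3/2$. ∎

### 4.4 Proof of Proposition 2.1(i)

Fix $p=\min\{p_*,p_1/2\}$, and take $c_2$ and $j_0$ from Lemma 4.4. Given $J\ge j_0$, let $k$ be large enough for the lemma to apply to every $j\in[j_0,J]$. Put
$$b_j=c_216^{j\delta}w_{k-j-1},\qquad \Sigma=\sum_{j=j_0}^Jb_j,\qquad X=\sum_{j=j_0}^Jb_j\,1_{\{N_j\ge c_216^{j\delta}\}} .$$
Then $0\le X\le\Sigma$ and $\mathbf E[X]\ge p_1\Sigma$. Hence
$$\mathbf P[X\ge p_1\Sigma/2]\ge p_1/2\ge p .$$
By Lemma 4.3, $W(S[0,16^k])\ge X/3$. Therefore $w_k\ge p_1\Sigma/6$, which is the assertion with $c_0=p_1c_2/6$. ∎

## 5 High probability

We now prove Proposition 2.1(ii). We look for a crossing near the start of the walk that the rest of the walk never bypasses. In the plane, recurrence makes this unlikely at any one scale, so we use long ranges of scales.

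### 5.1 One trial

Let $m=16^l$ and $r=4^l$. Let $G_l$ be the event that

- $S[0,m]\subset\mathbb B(5r/2)$ and $|S_m-2re|\le r/10$;
- $S[m,2m]$ is a crossing with $W\ge w_l$;
- $S[2m,3m]\subset\{x_1\ge7.5r\}$ and $|S_{3m}-30re|\le r$.

For large $l$ we have $\mathbf P[G_l]\ge c$. On $G_l$, the path $S[0,2m]$ lies in $\mathbb B(10r)$. The potential of $S[m,2m]$ equals $0$ for $x_1\le2.9r$ and $1$ for $x_1\ge7.1r$.

For $K>l$, put
$$E_l^K=G_l\cap\bigl\{S[3m,16^K]\cap\mathbb B(10r)=\emptyset\bigr\}.$$

**Lemma 5.1.** *There is $c_3>0$ such that, for every integer $A\ge2$ and all sufficiently large $K$,*
$$\mathbf P\Bigl[\,\bigcup_{l=K-A^2}^{K-A}E_l^K\Bigr]\ge c_3 .$$

**Proof.** Put $h(s)=1/s$ if $d=2$ and $h(s)=1$ if $d=3$. A walk started within distance $r$ of $30re$ avoids $\mathbb B(10r)$ for $(16^s-3)m$ steps with probability comparable to $h(s)$, for $s\ge1$. This is the usual escape estimate; see [LL, Chapter 6].

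By the Markov property, for $l<l'<K$,
$$\mathbf P[E^K_l]\asymp h(K-l),\qquad \mathbf P[E^K_l\cap E^K_{l'}]\le C\,h(l'-l)\,h(K-l').$$
Let $H=\sum_{s=A}^{A^2}h(s)$. In both dimensions, $H\ge c$ and $\sum_{s=1}^{A^2}h(s)\le CH$. The number of events that occur thus has mean at least $cH$ and second moment at most $CH^2$. The lemma follows from the Cauchy–Schwarz inequality. ∎

### 5.2 Proof of Proposition 2.1(ii)

Fix $\varepsilon>0$, and choose $I$ with $(1-c_3)^I\le\varepsilon/2$. We choose integers
$$L_1=1,\ A_1,\ L_2,\ A_2,\ \dots,\ A_I,\ L_{I+1}$$
in this order, independently of $n$. Write $K_i=k-L_i$ and $s_i=2\cdot16^{K_{i+1}}$.

Given $L_i$, choose $A_i\ge2$ so large that, for all large $k$, a walk from $0$ visits $\mathbb B(10\cdot4^{K_i-A_i})$ between times $16^{K_i}$ and $16^{k+1}$ with probability at most $\varepsilon/(4I)$. This is possible by the invariance principle, since Brownian motion does not return to its starting point.

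Then choose $L_{i+1}>L_i+A_i^2$ so large that $S[0,s_i]$ has diameter at most $4^{K_i-A_i^2}$, except with probability $\varepsilon/(4I)$.

Trial $i$ succeeds if the translated walk $(S_{s_i+t}-S_{s_i})_{t\ge0}$ satisfies the event of Lemma 5.1 with $K=K_i$ and $A=A_i$. It depends only on the increments in $[s_i,s_i+16^{K_i}]$. These intervals do not overlap and lie in $[0,n]$, so the trials are independent.

Apply the bound defining $A_i$ to this translated walk. With probability at least $1-\varepsilon$, some trial succeeds and none of the $2I$ exceptional events occurs.

Suppose that this happens, and that trial $i$ succeeds at scale $l$. Take $S_{s_i}$ as the origin, with $m=16^l$ and $r=4^l$. Then
$$S[0,s_i+m]\subset\mathbb B(5r/2),\qquad S[s_i+2m,s_i+3m]\subset\{x_1\ge7.5r\},$$
and $S[s_i+3m,n]$ avoids $\mathbb B(10r)$. The potential of the crossing $S[s_i+m,s_i+2m]$ therefore extends consistently to the whole path, by $0$ before the crossing and by $1$ after it. Its energy is at most $1/w_l$, so $R_n\ge w_l$.

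Since $k-L_{I+1}\le l\le k$, this proves (ii) with $L=L_{I+1}$, and completes the proof of Theorem 1.1. ∎
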